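\documentclass[11pt,oneside]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\ch}{\mathrm{char}}

\begin{document}

\title[Selmer groups of symmetric powers of Hida families]{Cotorsionness and trivial zeros for Selmer groups of symmetric powers of Hida families}
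\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime and $\rho$ the Galois representation of a non-CM Hida family. We prove that the Selmer group of every Dirichlet twist of $\Sym^{2n}\rho\otimes\det^{-n}$ over the cyclotomic $\Z_p$-extension of $\Q$ is cotorsion. No hypothesis on the residual representation, the coefficient ring or the $\Lc$-invariant is needed. For critical twists, the trivial zero is simple exactly when the $\Lc$-invariant is non-zero, and under mild residual conditions we compute the characteristic ideal at every finite layer. We prove X.~Zhang's non-vanishing conjecture for all $n$ under a local condition on $\bar\rho$ at $p$, and for all but finitely many $n$ for a class of families which meet a CM family.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the Iwasawa theory of the representations $\Ac^n(\rho)=\Sym^{2n}\rho\otimes(\det\rho)^{-n}$, where $p$ is an odd prime and $\rho$ is the Galois representation of a $p$-adic cuspidal Hida family $\mu$ without complex multiplication.

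We begin with earlier work. Greenberg \cite{Gr} attached an $\Lc$-invariant to such representations and related its non-vanishing to the order of the trivial zero. For $n=1$ this invariant is a logarithmic derivative of the $U_p$-eigenvalue, so it is non-zero along the family \cite{Hi04}. In that case Hida \cite{Hi00} proved cotorsionness and a leading term formula under residual hypotheses. For larger $n$, Hida and Tilouine \cite{HT} related the Selmer group over $\Q$ to congruences on unitary groups. Zhang extended their work to the cyclotomic tower, with the following result.

\begin{theorem}[\cite{Zh}]\label{zhang}
Suppose that $\Sym^n\bar\rho$ has big image $(\mathbf{Big})$, distinct diagonal characters at $p$ $(\mathbf{Dist})$, and regular unipotent ramification at the primes dividing the square-free tame level $(\mathbf{RegU})$. Suppose that the coefficient ring is regular and that the $\Lc$-invariants of $\Ac^1(\rho),\dots,\Ac^n(\rho)$ are non-zero. Then the cyclotomic Selmer group of $\Ac^n(\rho)$ is cotorsion. Its characteristic power series has a simple trivial zero and is related, up to powers of $p$, to the congruence ideals of the finite layers.
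\end{theorem}

Zhang conjectured that these $\Lc$-invariants never vanish. For $n>1$ there are formulas for them \cite{Ha1,HJ}. To our knowledge, the cases of non-vanishing in the literature are CM forms \cite{Gr,Ha2} and Steinberg forms with non-zero Mazur--Tate--Teitelbaum invariant, such as Tate curves \cite{Gr,BDGP}.

To state our results, let $B$ be the integral closure of the weight algebra $\Lambda$ in a finite extension $\Kc$ of its fraction field over which $\mu$ is defined. Let $\psi$ be a $B$-valued primitive Dirichlet character of conductor not divisible by $p^2$, and put
\[V=\Ac^n(\rho)\otimes\psi\qquad(n\geq1).\]
We call $V$ \emph{critical} if $\psi(-1)=(-1)^{n+1}$, and \emph{exceptional} if in addition $\psi(p)=1$. Let $F^mV$ be the ordinary filtration, let $T\subset V$ be any Galois stable $B$-lattice, and put $F^mT=T\cap F^mV$. Write $W=T\otimes_BB^*$ and $W/F^mW=(T/F^mT)\otimes_BB^*$, where $*$ is the Pontryagin dual. For the layers $\Q_k$ $(0\leq k\leq\infty)$ of the cyclotomic $\Z_p$-extension, the dual Selmer group is
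\[X_k=\ker\Big(H^1(\Q_k,W)\to\prod_{v\nmid p}H^1(I_v,W)\times\prod_{v\mid p}H^1(I_v,W/F^1W)\Big)^*.\]
It is a finitely generated module over $R=B[[\mathrm{Gal}(\Q_\infty/\Q)]]=B[[S]]$.

The unitary groups of \cite{Zh} are attached to an imaginary quadratic field $K$ in which $p$ splits. Their adjoint representations are sums of the exceptional representations $\Ac^n(\rho)\otimes\epsilon_K^{n+1}$, where $\epsilon_K$ is the quadratic character of $K$ (see the proof of Proposition \ref{point}). The twist is not displayed in \cite{Zh}, and we understand Theorem \ref{zhang} with it.

\begin{theorem}\label{main}
Let $\mu$ be any non-CM Hida family and $n\geq1$.
\begin{enumerate}
\item For every $\psi$, the $R$-module $X_\infty$ is torsion. The same holds for every arithmetic specialization of $V$.
\item If $V$ is critical, no prime factor of $\ch_R(X_\infty)$ divides any of the polynomials $((1+S)^{p^k}-1)/S$. If moreover $\psi(p)\neq1$, then $S$ does not divide $\ch_R(X_\infty)$.
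\item If $V$ is exceptional, then $S$ divides $\ch_R(X_\infty)$. It does so exactly once if and only if the invariant $\Lc(V)\in\Kc$ is non-zero.
\end{enumerate}
\end{theorem}

Thus none of the hypotheses of Theorem \ref{zhang} is needed for cotorsionness. The next theorem gives the relation with the finite layers, with no unspecified power of $p$.

\begin{theorem}\label{layers}
Let $V$ be exceptional. Suppose that $\rho$ takes values in $\GL_2(B)$, and let $T=\Ac^n(B^2)\otimes\psi$. Assume $\mathbf{Dist}$ and $H^0(\Q,\bar T)=H^0(\Q,\bar T^\vee(1))=0$. Then $X_k$ is $B$-torsion for $k<\infty$, and there are generators $L(S)$ of $\ch_R(X_\infty)$ and $\eta$ of $\ch_B(X_0)$ such that
\[L'(0)=-\frac{\Lc(V)}{\log_p(1+p)}\,\eta,\qquad
\ch_B(X_k)=\Big(\eta\prod_{\zeta^{p^k}=1,\ \zeta\neq1}L(\zeta-1)\Big).\]
\end{theorem}

When $p>2n$, the condition on $H^0$ follows from $\mathbf{Big}$. We assume neither $\mathbf{RegU}$, nor that $B$ is regular, nor that $\Lc(V)\neq0$. Wherever an $R=T$ theorem identifies $\ch_B(X_k)$ with a quotient of congruence ideals, as in \cite{HT,Zh}, the second formula computes that quotient.

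We now turn to the non-vanishing conjecture. Let $\F$ be the residue field of $B$ and $\omega$ the Teichm\"uller character.

\begin{theorem}\label{steinberg}
Assume one of the following.
\begin{enumerate}
\item $\mu$ passes through an elliptic curve over $\Q$ with multiplicative reduction at $p$.
\item $\bar\rho$ is irreducible, and its restriction to $G_{\Q_p}$ is a twist of $\left(\begin{smallmatrix}\omega&*\\0&1\end{smallmatrix}\right)$, where the Kummer class of $*$ in $\Q_p^\times\otimes\F$ is not a multiple of the class of $p$.
\end{enumerate}
Then $\Lc(V)\neq0$ for all $n$ and all $\psi$ such that $V$ is exceptional.
\end{theorem}

Case (1) only combines Greenberg's local calculation and \cite{BDGP} with Section 2. Case (2) applies to all Hida families with the given residual representation, whatever their tame level. It covers every elliptic curve with good reduction and $a_p\equiv\pm1\pmod p$ whose $p$-torsion is irreducible and wildly ramified at $p$, because $*$ is then the non-zero class of a unit.

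Both cases rest on a member of the family which is Steinberg at $p$. The last theorem needs no such member. Let $K$ be an imaginary quadratic field in which $p=\pf\bar\pf$ splits, and let $j$ be a complex conjugation. Let $\Sigma$ be a finite set of primes containing $p$ and the ramified primes. For a character $\phi$ of $G_{K,\Sigma}$ with values in a $p$-adic field, put
\[\Sel_\Sigma(\phi)=\ker\big(H^1(G_{K,\Sigma},\phi)\to H^1(K_{\bar\pf},\phi)\big).\]

\begin{theorem}\label{cm}
Suppose that at some height one prime $P\nmid p$ of $B$ we have $\rho_P\simeq\Ind_K^\Q\xi$, where $\phi=\xi/\xi^j$ has infinite order. Choose $\xi$ so that it gives the action of $G_{K_\pf}$ on the ordinary line, and assume that $\Sel_\Sigma(\phi^m)=0$ for all $m\geq2$. Then
\[\Lc\big(\Ac^n(\rho)\otimes\epsilon_K^{n+1}\big)\neq0\quad\text{for all but finitely many }n.\]
\end{theorem}

Proposition \ref{exist} produces infinitely many non-CM families satisfying these hypotheses. In the situations of Theorems \ref{steinberg} and \ref{cm} the trivial zero is simple, and Greenberg's invariant is non-zero for all but finitely many classical members. We do not prove that $\Lc(V)\neq0$ for every Hida family. By Theorem \ref{main}(3), that conjecture is equivalent to the simplicity of the trivial zero.

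The deep input is the work of Newton and Thorne \cite{NT1,NT2,Th}. Cotorsionness follows from it by specializing at a non-trivial character of the tower, where no $\Lc$-invariant intervenes. The idea behind Theorem \ref{cm} is that, near a CM point, the equations defining a Selmer class depend polynomially on $n$. This lets us transfer the known case $n=1$ to almost all $n$.

Section 2 treats arithmetic points and defines $\Lc(V)$. Section 3 proves Theorems \ref{main} and \ref{layers}. Section 4 proves the non-vanishing theorems.

\medskip
\paragraph*{\textbf{Notations}}
We write $G_\Sigma$ for the Galois group of the maximal extension $\Q_\Sigma/\Q$ unramified outside $\Sigma\cup\{\infty\}$, and $G_\ell\supset I_\ell$ for decomposition and inertia groups. The cyclotomic character is $\chi$. Characters of $G_p$ are viewed as characters of $\Q_p^\times$, with $p$ corresponding to an arithmetic Frobenius, and $\log_pp=0$. Linear duals are denoted by $\vee$, reduction modulo the maximal ideal $\mathfrak m$ of $B$ by a bar, and $\dim H^i$ by $h^i$. We put $\Gamma=\mathrm{Gal}(\Q_\infty/\Q)$, $w_k=(1+S)^{p^k}-1$, $N_k=w_k/S$, $R_k=R/w_k$, $R_\infty=R$ and $E_k=\Q_k\Q_p$.

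We use the following facts from Hida theory \cite{Hi86,Wi88}. The representation $\rho|_{G_p}$ has a stable line with unramified quotient. Let $\delta$ be the character of the line divided by that of the quotient. Then $G_p$ acts on $\gr^mV$ by $\delta^m\psi$ for $|m|\leq n$, and $\mathbf{Dist}$ means that $\bar\delta^m\neq1$ for $1\leq m\leq n$. We have $\Lambda=\Z_p[[\delta(1+p)-1]]$.

A height one prime $P\nmid p$ is \emph{arithmetic} if $\delta\bmod P$ equals $\chi^{a+1}$ on an open subgroup of $I_p$, for an integer $a\geq0$. The specialization $\rho_P$ then belongs to a newform of weight $a+2$, which is not CM \cite[Remark 9]{GV}. Finally, $\delta(p)$ is a root of unity times $\mu(U_p)^{-2}$. Its specializations have infinitely many complex absolute values, so $\delta(p)$ is transcendental over $\Q_p$.

\section{Selmer groups at arithmetic points}

For a $G_\Sigma$-module $M$ with a $G_p$-stable filtration, and $i\in\{0,1\}$, put
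\[\Sc^i(M)=\ker\big(H^1(G_\Sigma,M)\to H^1(G_p,M/F^iM)\big).\]
Suppose that $H^0(G_p,M/F^0M)=0$. Then the restriction of a class $f\in\Sc^0(M)$ comes from a unique element of $H^1(G_p,F^0M)$. We write $f_0$ for its image in $H^1(G_p,\gr^0M)$.

\subsection{A vanishing theorem}

\begin{theorem}\label{NT}
\begin{enumerate}
\item \textup{(\cite{NT1})} All symmetric powers of a non-CM newform of weight at least $2$ are cuspidal automorphic.
\item \textup{(\cite[Theorem A]{Th}, extending \cite{NT2})} Let $K$ be a CM field with maximal real subfield $K^+$. Let $r$ be the $p$-adic representation attached to a polarizable, regular algebraic, cuspidal automorphic representation of a general linear group over $K$. If $r$ is irreducible over $K(\zeta_{p^\infty})$, then $H^1_f(K^+,\mathrm{ad}\,r)=0$.
\end{enumerate}
\end{theorem}

In (2), a complex conjugation $j$ acts on $\mathrm{ad}\,r$ as minus the adjoint for the symmetric pairing which defines the polarization.

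In the next proposition $P$ is arithmetic, $\psi$ may have any conductor, and $V_P=\Ac^n(\rho_P)\otimes\psi$. Let $\Sel(V_P)$ be the space of classes which are unramified outside $p$ and die in $H^1(I_p,V_P/F^1)$. Let $\Sel^\perp(V_P)\subset H^1(G_\Sigma,V_P^\vee(1))$ be defined by the orthogonal local conditions.

\begin{proposition}\label{point}
Assume $\psi(-1)=(-1)^{n+1}$.
\begin{enumerate}
\item For $\ell\neq p$ we have $H^0(G_\ell,V_P^\vee(1))=0$, and every class in $H^1(G_\ell,V_P)$ is unramified.
\item $\Sel(V_P)=0$ and $\Sel^\perp(V_P)=0$. In particular $\Sc^1(V_P)=0$.
\item $\Sc^0(V_P)$ is a line, and $f_0$ is ramified for every non-zero $f$ in it.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By local-global compatibility and the Ramanujan bound, the Weil--Deligne representations of $\rho_P$ are pure at all primes, including $p$. So those of $V_P^\vee(1)$ are pure of weight $-2$, and Frobenius does not have the eigenvalue $1$ on the kernel of monodromy. With local duality this gives (1). It also gives $H^1_f(G_p,V_P)=H^1_g(G_p,V_P)$, by \cite[Corollary 3.8.4]{BK}.

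(2) Let $K$ be an imaginary cyclotomic field over which $\psi$ becomes trivial, and put $r=\Sym^n\rho_P$. The Zariski closure of the image of $\rho_P$ contains $\mathrm{SL}_2$, so $r$ is irreducible over every abelian extension of $\Q$. By Theorem \ref{NT}(1) and solvable base change, Theorem \ref{NT}(2) applies to $r|_{G_K}$.

Let $(\,,)$ be the $\mathrm{SL}_2$-invariant form on $\Sym^n$, of sign $(-1)^n$, and let $\dagger$ be its adjoint. The symmetric pairing of the polarization is $(v,r(j)v')$. Hence $j$ acts on $\mathrm{ad}\,r$ by $A\mapsto-r(j)A^\dagger r(j)$. The summand $\Ac^i$ of $\mathrm{End}(\Sym^n)$ is generated by the $i$-th power of a nilpotent element of $\mathfrak{sl}_2$, so $\dagger$ acts on it by $(-1)^i$. Therefore
\[\mathrm{ad}\,r=\bigoplus_{i=0}^n\Ac^i(\rho_P)\otimes\epsilon_{K/K^+}^{\,i+1}.\]
As $\psi|_{G_{K^+}}=\epsilon_{K/K^+}^{n+1}$, we get $H^1_f(\Q,V_P)=0$. The local condition at $p$ defining $\Sel(V_P)$ lies in $H^1_g$: apply \cite[Lemma 2]{Fl} over a finite extension where inertia acts on the graded pieces by powers of $\chi$. So $\Sel(V_P)=0$.

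No graded piece of $V_P/F^1$ equals $\chi$. The image of $H^1(G_p,V_P/F^1)$ in $H^1(I_p,V_P/F^1)$ therefore has dimension $h^1-h^0=n+1$. So the local condition at $p$ has dimension at least $n+h^0(G_p,V_P)$. Since $\dim V_P^{j=1}=n$, the Greenberg--Wiles formula gives $\dim\Sel^\perp(V_P)\leq\dim\Sel(V_P)=0$.

(3) If $f_0$ is unramified, then $f\in\Sel(V_P)=0$. So $\Sc^0(V_P)$ injects into the quotient of $H^1(G_p,\psi)$ by the unramified classes, which is a line. On the other hand, the Euler characteristic formulas give $h^1(G_\Sigma,V_P)\geq n+1$ and $h^1(G_p,V_P/F^0)=n$.
\end{proof}

\subsection{The $\Lc$-invariant of the family}

Let $V$ be exceptional. By Proposition \ref{point}(3), $\Sc^0(V_P)$ has a generator with $f_0=\log_p-\Lc(V_P)\,\mathrm{ord}_p$. The number $\Lc(V_P)$ is Greenberg's invariant. We define the cohomology of $V$ as that of $T$ tensored with $\Kc$.

\begin{proposition}\label{family}
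$\Sc^0(V)$ is a line. It has a generator with $f_0=\log_p-\Lc(V)\,\mathrm{ord}_p$ for a unique $\Lc(V)\in\Kc$. At every arithmetic $P$, the element $\Lc(V)$ lies in $B_P$ and specializes to $\Lc(V_P)$.
\end{proposition}

\begin{proof}
Let $t\in B$ generate $PB_P$. For $(G,M)=(G_\Sigma,T)$ or $(G_p,T/F^0T)$, we have exact sequences of finitely generated modules
\begin{equation}\label{bc}
0\to H^i(G,M)_P/t^r\to H^i(G,M_P/t^r)\to H^{i+1}(G,M)_P[t^r]\to0.
\end{equation}
For all but finitely many $P$ they give $\Sc^0(T)_P/t=\Sc^0(V_P)$, by generic freeness. So $\Sc^0(V)$ is a line.

For every arithmetic $P$ we have $H^0(G,M_P/t)=0$, so $H^1(G,M)_P$ is torsion-free in both cases. Thus $\Sc^0(T)_P$ is a free direct summand of $H^1(G_\Sigma,T)_P$. Its generator reduces to a generator of $\Sc^0(V_P)$, and $f\mapsto f_0$ commutes with reduction.
\end{proof}

The sequences \eqref{bc} hold at any height one prime $P\nmid p$. Passing to the limit over $r$, where the right-hand terms form a pro-zero system, we obtain
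\begin{equation}\label{complete}
H^i(G,M\otimes_B\widehat{B_P})=H^i(G,M)\otimes_B\widehat{B_P}.
\end{equation}
On the left we use cochains which are continuous modulo every power of $t$.

\section{Selmer groups over the cyclotomic tower}

\subsection{Cotorsionness}

Define $X_k^\Sigma$ like $X_k$, but with no condition at the primes above $\Sigma\setminus\{p\}$. For $i\in\{0,1\}$ put
\[Y_k^i=\ker\big(H^1(\Q_\Sigma/\Q_k,W)\to H^1(E_k,W/F^iW)\big)^*.\]
Local duality gives an exact sequence
\begin{equation}\label{imprim}
\Hc_k\to X_k^\Sigma\to X_k\to0,\qquad
\Hc_k=\bigoplus_{\ell\in\Sigma\setminus\{p\}}\big(T^\vee(1)^{I_\ell}\otimes_BR_k\big)/(\Fr_\ell-1).
\end{equation}
Inflation--restriction gives an exact sequence
\begin{equation}\label{strict}
J\to X_\infty^\Sigma\to Y_\infty^1\to0.
\end{equation}
Here $J$ is the module of Frobenius invariants in the coinvariants of $(T/F^1T)^\vee$ under the inertia group of $E_\infty$. It is finitely generated over $B$.

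A \emph{point} $x=(P,\theta)$ is an arithmetic specialization $B\to\overline\Q_p$ together with a continuous character $\theta\colon\Gamma\to\overline\Q_p^\times$. It defines a map $R\to\overline\Q_p$, and we write $M(x)$ for the fibre of an $R$-module $M$.

\begin{lemma}\label{control}
If $H^0(G_p,(V_P/F^i)\otimes\theta)=0$, then $Y^i_\infty(x)$ is canonically dual to $\Sc^i(V_P\otimes\theta)$.
\end{lemma}

\begin{proof}
Write $H_q(G,M)=H^q(G,M^*)^*$. Let $M=T^\vee\otimes_BR$ and $M^i=(T/F^iT)^\vee\otimes_BR$, with the inverse tautological action on $R$. By Shapiro's lemma, $Y^i_\infty$ is the cokernel of $H_1(G_p,M^i)\to H_1(G_\Sigma,M)$.

Let $s\in\Z_p[S]$ be the minimal polynomial of $S(x)$, and let $t\in B$ generate $PB_P$. The sequence $(s,t)$ is regular on $M$ and $M^i$, and it generates the maximal ideal of the local ring at $x$. By hypothesis and the irreducibility of $V_P$, the two fibres have $H_0=0$. By Nakayama's lemma, $H_0$ of both modules and of their quotients vanishes after localization at $x$. The long exact sequences for multiplication by $s$ and then by $t$ now show that $H_1$ commutes with passage to the fibre. So does the cokernel.
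\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
The module $Y_\infty^1$ is a quotient of $Y_\infty^0$. By \eqref{imprim} and \eqref{strict}, it suffices to find one point where one of these two modules has zero fibre. Fix an arithmetic $P$.

If $V$ is critical, take $\theta$ of finite order with $\psi\theta|_{G_p}\neq1$. Then $Y_\infty^1(x)=0$, by Lemma \ref{control} and Proposition \ref{point}(2).

Otherwise, let $\theta_1$ be a character of $\Gamma$ of finite order, and put
\[V'=\Ac^n(\rho_P)\otimes\psi^{-1}\omega\theta_1^{-1},\qquad\theta=\theta_1\chi\omega^{-1}.\]
Proposition \ref{point} applies to $V'$, and $V'^\vee(1)=V_P\otimes\theta$. For all but finitely many $\theta_1$, the groups
\[H^0(G_\ell,V')\ \ (\ell\in\Sigma\setminus\{p\}),\qquad H^0(G_p,V'/F^1),\qquad H^0(G_p,(V_P/F^0)\otimes\theta)\]
vanish. The local conditions of $\Sel(V')$ are then zero at $\Sigma\setminus\{p\}$, and the image of $H^1(G_p,F^1V')$ at $p$. Hence $\Sc^0(V_P\otimes\theta)=\Sel^\perp(V')=0$, and $Y^0_\infty(x)=0$.

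For a lattice in a single specialization $V_P$, the same proof applies with $t$ omitted.
\end{proof}

\subsection{The trivial zero}

Let $Z_k$ be the maximal abelian pro-$p$ quotient of $G_{E_k}$. For $k<\infty$ it is the $p$-adic completion of $E_k^\times$, written additively. Let $U_k\subset Z_k$ be the inertia subgroup. Choose norm-compatible uniformizers $\pi=(\pi_k)\in Z_\infty$ with $\pi_0=p$, for instance the norms of $1-\zeta_{p^{k+1}}$. The following lemma is classical.

\begin{lemma}\label{units}
We have $U_\infty=S\Z_p[[S]]\pi$. For $k<\infty$,
\[Z_k=\Z_p[[S]]\pi_k+\Z_p\cdot(1+p),\qquad U_k=S\Z_p[[S]]\pi_k+\Z_p\cdot(1+p).\]
\end{lemma}

\begin{proof}
Since $\Gamma$ has cohomological dimension one, the sequence $0\to Z_\infty/w_k\to Z_k\to\Gamma^{p^k}\to0$ is exact. For $k=0$ the kernel is generated by $p$, so $\pi$ generates $Z_\infty$. The element $1+p\in E_k^\times$ has norm $(1+p)^{p^k}$, so it maps to a generator of $\Gamma^{p^k}$. This describes $Z_k$, and $U_k$ is the kernel of the valuation.
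\end{proof}

Let $V$ be exceptional, and write $Y=Y^0_\infty$. Choose $0\neq b\in B$ which kills $H^0(\Q_\infty,W)$ and $H^0(E_\infty,W/F^0W)$, and such that $(\gr^0W)^*[1/b]$ is free. This is possible because $V$ is irreducible over $\Q_\infty$ and $\delta(p)$ is not a root of unity.

\begin{lemma}\label{structure}
After inverting $b$, there are elements $y,u\in Y$ such that
\[X^\Sigma_\infty=Y/RSy,\qquad X_k^\Sigma=Y/(w_kY+RSy+BN_ku)\quad(k<\infty).\]
Let $x=(P,\theta)$ be a point with $b\notin P$ and $\theta$ of finite order. Then $Y$ is free of rank one at $x$. If $\theta\neq1$, then $y(x)\neq0$. If $\theta=1$, then $u(x)\neq0$ and
\[y(x)=-\frac{\Lc(V_P)}{\log_p(1+p)}\,u(x).\]
\end{lemma}

\begin{proof}
We argue modulo modules killed by a power of $b$, and identify $\gr^0W$ with $B^*$. Inflation--restriction gives $Y^0_k=Y/w_kY$.

Let $I$ be the inertia group of $E_k$. Then $\Fr-1$ is surjective on the dual of $(W/F^0W)^I$, which is finitely generated over $B$. By Cayley--Hamilton it has an inverse which is a polynomial in $\Fr$. It is therefore bijective on $(W/F^0W)^I$ and on its quotients. This has two consequences. First, $H^1(E_k,W/F^0W)$ injects into $H^1(I,W/F^0W)$. Second, a Frobenius invariant class in $H^1(I,\gr^0W)$ which dies in $H^1(I,W/F^1W)$ is zero. So $(X_k^\Sigma)^*$ consists of the classes $f\in(Y_k^0)^*$ with $f_0$ unramified.

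The dual of $f\mapsto f_0$ is a map $Z_k\widehat\otimes B\to Y_k^0$, and $X_k^\Sigma$ is the quotient of $Y_k^0$ by the image of $U_k\widehat\otimes B$. Let $y$ be the image of $\pi$, and let $u$ lift the image of $1+p$ in $Y^0_0$. The inclusion $Z_0\to Z_k$ is dual to corestriction, and $\mathrm{res}\circ\mathrm{cor}=N_k$. So the image of $1+p\in Z_k$ is $N_ku$. The two presentations now follow from Lemma \ref{units}.

By Lemma \ref{control} and Proposition \ref{point}(3), $Y(x)$ is a line. These points $x$ are Zariski dense in $\mathrm{Spec}\,R$, so $Y$ has rank one. Being cyclic at $x$, it is free there.

Let $f$ generate $\Sc^0(V_P\otimes\theta)$, and let $\theta$ have order $p^k$. The restriction of $f_0$ to $E_k$ is a non-zero homomorphism on $Z_k$, and the value of $y(x)$ on $f$ is $f_0(\pi_k)$. If $\theta\neq1$, this homomorphism is an eigenvector for a non-trivial character of $\Gamma$. It then kills $1+p$, so it cannot kill $\pi_k$, by Lemma \ref{units}. If $\theta=1$, the values of $y(x)$ and $u(x)$ on $f$ are $f_0(p)$ and $f_0(1+p)$.
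\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2) and (3)]
Let $Q$ be a height one prime of $R$ dividing some $w_k$. Then $Q\cap B=0$. Above every arithmetic $P$ there is a point $x=(P,\theta)$ on $\mathrm{Spec}\,R/Q$, with $\theta$ of finite order. The module $T^\vee(1)^{I_\ell}$ is saturated in $T^\vee(1)$, so its fibre injects into $V_P^\vee(1)^{I_\ell}$. Proposition \ref{point}(1) then gives $\Hc_\infty(x)=0$. Hence $X_{\infty,Q}=X^\Sigma_{\infty,Q}$.

Suppose that $\psi(p)\neq1$. As $\psi$ is tame at $p$, it is non-trivial on $G_{E_\infty}$. So $G_{E_\infty}$ acts non-trivially on every graded piece of $V/F^1V$, and $J$ is $B$-torsion. Also $Y^1_\infty(x)=0$, by Lemma \ref{control} and Proposition \ref{point}(2). Hence $X_{\infty,Q}=0$.

Suppose that $\psi(p)=1$. By Lemma \ref{structure}, $Y_Q$ is free of rank one and $X_{\infty,Q}=Y_Q/R_QSy$. If $Q\neq(S)$, then $Sy$ generates $Y_Q$. If $Q=(S)$, the length is at least one, with equality if and only if $y$ generates $Y_Q$. This happens if and only if $y(P,1)\neq0$ for almost all arithmetic $P$. By Proposition \ref{family}, that means $\Lc(V)\neq0$.
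\end{proof}

\subsection{The finite layers}

\begin{proof}[Proof of Theorem \ref{layers}]
Since $\bar\delta\neq1$, the ordinary line is an eigenspace of an element of $G_p$ with residually distinct eigenvalues. It is thus a direct summand of $B^2$, and all $\gr^mT$ are free. As $\Gamma$ is pro-$p$, the hypotheses allow us to take $b=1$.

\textbf{Step 1: a presentation of $Y$.} Let $\mathcal T=T\otimes_BR$, with the tautological action on $R$, and put
\[C=\mathrm{Cone}\big(R\Gamma(G_\Sigma,\mathcal T)\to R\Gamma(G_p,\mathcal T/F^0\mathcal T)\big)[-1].\]
This complex is perfect and its formation commutes with base change \cite[Proposition 1.6.5]{FK}. We have $Y^*=H^1(C\otimes^L_RR^*)$.

The complex $C\otimes_R^L\F$ has $H^0=0$. By Poitou--Tate duality, its $H^3$ is a quotient of $H^0(\Q,\bar T^\vee(1))^*=0$. Its Euler characteristic is $-(n+1)+n=-1$. So $C$ is represented by free modules of ranks $r+1$ and $r$ in degrees $1$ and $2$, and
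\[Y=\mathrm{coker}(A\colon R^r\to R^{r+1}).\]
Define $d\colon Y\to R$ by $d(v)=\det(A\,|\,v)$. It is an isomorphism wherever $Y$ is free of rank one. By Lemma \ref{structure}, $d(y)$ lies in no height one prime dividing $N_k$, and $d(u)(0)\neq0$. Moreover
\begin{equation}\label{ratio}
d(y)(0)=-\frac{\Lc(V)}{\log_p(1+p)}\,d(u)(0),
\end{equation}
since this holds at every arithmetic $P$.

\textbf{Step 2: the modules $X_k^\Sigma$.} The module $X^\Sigma_\infty$ is presented by a square matrix of determinant $L^\Sigma=S\,d(y)$. For $k<\infty$, the module $X_k^\Sigma$ is the cokernel of
\[R_k^r\oplus SR_k\oplus BN_k\to R_k^{r+1},\qquad(v,a,a')\mapsto Av+ay+a'u.\]
Both sides are free $B$-modules of the same rank. The natural inclusion of the source in $R_k^{r+1}$ has cokernel $R/(S,N_k)=B/p^k$. After inverting $p$, our map becomes an $R_k[1/p]$-linear endomorphism. Its determinant is $d(u)(0)$ at $S=0$, and $d(y)(\zeta-1)$ at $S=\zeta-1\neq0$. Since $\prod_{\zeta\neq1}(\zeta-1)=p^k$, we conclude that $X_k^\Sigma$ is torsion and that $\ch_B(X_k^\Sigma)$ is generated by
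\[p^k\,d(u)(0)\prod_{\zeta\neq1}d(y)(\zeta-1)=d(u)(0)\prod_{\zeta\neq1}L^\Sigma(\zeta-1).\]

\textbf{Step 3: the primes $\ell\neq p$.} We claim that the first map in \eqref{imprim} is injective. For $k<\infty$, Poitou--Tate duality shows that its kernel is a quotient of the submodule $D_k\subset H^1(\Q_\Sigma/\Q_k,T^\vee(1))$ defined by the local conditions orthogonal to those of $X_k^*$. This $H^1$ is torsion-free over $B$, because $H^0(\Q_k,\bar T^\vee(1))=0$. So, at almost every arithmetic $P$, a non-zero element of $D_k$ would specialize to a non-zero element of $\bigoplus_{\theta^{p^k}=1}\Sel^\perp(V_P\otimes\theta)$. This space is zero by Proposition \ref{point}(2). The claim follows for $k<\infty$, and for $k=\infty$ by passage to the limit.

The modules $T^\vee(1)^{I_\ell}$ are free at all primes of $B$ of height at most one. Let $e$ be the product over $\ell$ of the determinants of $\Fr_\ell-1$ on $T^\vee(1)^{I_\ell}\otimes_BR$. It lies in $R$, which is normal. Then $\ch_R(\Hc_\infty)=(e)$ and $\ch_B(\Hc_k)=(\prod_{\zeta^{p^k}=1}e(\zeta-1))$. Put
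\[L=L^\Sigma/e,\qquad\eta=d(u)(0)/e(0).\]
Characteristic ideals are multiplicative in exact sequences, so the theorem follows from Step 2 and \eqref{ratio}.
\end{proof}

\section{Non-vanishing of $\Lc$-invariants}

\subsection{Case of a Steinberg point}

The next lemma is Greenberg's calculation for Tate curves \cite{Gr}.

\begin{lemma}\label{tate}
Let $P$ be arithmetic with $\delta\equiv\chi\pmod P$, and let $q$ be the Kummer class of the extension $\rho_P|_{G_p}$. If $\log_pq\neq0$, then $\Lc(V)\neq0$ for every exceptional $V$.
\end{lemma}

\begin{proof}
In the monomial basis, $F^0V_P/F^2V_P$ is the extension of $1$ by $\chi$ of class $nq$. For $f\in\Sc^0(V_P)$, the class $f_0$ lifts to this extension, so $f_0\cup q=0$. By local reciprocity $f_0(q)=0$, that is, $\log_pq=\Lc(V_P)\,\mathrm{ord}_pq$. Hence $\Lc(V_P)\neq0$, and Proposition \ref{family} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{steinberg}]
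In case (1), $q$ is the Tate period. It is transcendental by \cite{BDGP}, so $\log_pq\neq0$.

In case (2) we construct a suitable $P$, by a residual version of the cup product argument of \cite{GS}. As $\bar\rho$ is odd and irreducible, $\rho$ can be realized over $B$. The two characters of $\bar\rho|_{G_p}$ are distinct, so the ordinary line is a direct summand. It reduces to the unique stable line. Thus $\rho|_{G_p}$ is a twist of $\left(\begin{smallmatrix}\delta&q\\0&1\end{smallmatrix}\right)$ with $\bar\delta=\omega$. Put
\[\alpha=(\delta/\chi)(1+p)-1,\qquad\beta=(\delta/\chi)(p)-1.\]
Both lie in $\mathfrak m$, and $\Lambda=\Z_p[[\alpha]]$.

We claim that $\beta$ divides $\alpha$. If not, $\alpha$ generates a copy of $\F$ in $B'=B/(\beta B+\alpha\mathfrak m)$. In $B'$ we have $\delta=\chi\cdot(1+\alpha\lambda)$, where $\lambda\colon\Q_p^\times\to\F$ is the homomorphism with $\lambda(p)=0$ and $\lambda(1+p)=1$. The cocycle relation for $q$ becomes
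\[q(gh)-q(g)-\chi(g)q(h)=\alpha\,\lambda(g)\,\omega(g)\bar q(h).\]
So $\alpha\cdot(\lambda\cup\bar q)=0$ in $H^2(G_p,B'(1))=B'$. This forces $\lambda(\bar q)=0$, so $\bar q$ is a multiple of the class of $p$, contrary to the hypothesis.

Let $P$ be a height one prime containing $\beta$. It contains $\alpha$, so $P\cap\Lambda=(\alpha)$ and $\delta\equiv\chi\pmod P$. In particular $P$ is arithmetic. The class of $q\bmod P$ in $Z_0\otimes B/P$ lifts $\bar q$, so its coordinate along $1+p$ is a unit. Lemma \ref{tate} applies.
\end{proof}

\subsection{Case of a CM point}

We need a formal version of the Lyapunov--Schmidt reduction.

\begin{lemma}\label{linear}
Let $U,U'$ be vector spaces over a field $\kappa$. Let $D(\nu)=\sum_{r\geq0}t^rD_r(\nu)$, where $D_r(\nu)\in\mathrm{Hom}_\kappa(U,U')[\nu]$. Assume that $D_0$ does not depend on $\nu$ and has a finite-dimensional kernel. If $D(\nu)\colon U[[t]]\to U'[[t]]$ is injective for one $\nu\in\kappa$, then it is injective for all but finitely many $\nu\in\kappa$.
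\end{lemma}

\begin{proof}
Write $U=\ker D_0\oplus U^\circ$, and choose $h\colon U'\to U^\circ$ such that $hD_0$ is the identity on $U^\circ$. The restriction $\Theta(\nu)$ of $hD(\nu)$ to $U^\circ[[t]]$ is $1+O(t)$. It is invertible, and the coefficients of its inverse are polynomial in $\nu$. For a basis $v_1,\dots,v_s$ of $\ker D_0$, put
\[\tilde v_i(\nu)=v_i-\Theta(\nu)^{-1}hD(\nu)v_i.\]
These vectors form a $\kappa[[t]]$-basis of $\ker hD(\nu)$. So $D(\nu)$ is injective if and only if the vectors $D(\nu)\tilde v_i(\nu)$ are independent over $\kappa[[t]]$.

Suppose this holds at $\nu_0$. Linear forms on $U'$, applied coefficientwise, separate the elements of $U'[[t]]$. So there are forms $l_1,\dots,l_s$ such that $\det\big(l_{i'}(D(\nu)\tilde v_i(\nu))\big)$ is non-zero at $\nu_0$. This determinant lies in $\kappa[\nu][[t]]$. It can vanish only at the roots of one of its non-zero coefficients.
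\end{proof}

\begin{proof}[Proof of Theorem \ref{cm}]
Write $\widehat{B_P}=\kappa[[t]]$, $G_p=G_{K_\pf}$ and $V_n=\Ac^n(\rho)\otimes\epsilon_K^{n+1}$. Since $\phi^j=\phi^{-1}$ and $\phi$ has infinite order, class field theory gives $\tau\in I_p$ such that $\phi(\tau)$ is not a root of unity. The ordinary line therefore reduces to one of the two $G_K$-stable lines of $\rho_P$. Let $v_1$ generate it over $\kappa[[t]]$, and put $v_2=jv_1$. In the basis $(v_1,v_2)$, an element $g\in G_K$ acts by a matrix $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ with $b\equiv c\equiv0\pmod t$. If $g\in G_p$, then $c=0$.

\textbf{Step 1: interpolation in $n$.} For $\nu\in\kappa$, $m\in\Z$ and $g\in G_K$, define
\begin{align*}
g*_\nu z^m&=\Big(\frac ad\Big)^m\Big(1-\frac{bc}{ad}\Big)^{-\nu}\Big(1+\frac ca z^{-1}\Big)^{\nu+m}\Big(1+\frac bdz\Big)^{\nu-m}z^m,\\
(gj)*_\nu z^m&=-\,g*_\nu z^{-m}.
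\end{align*}
The first line is the usual formula for the principal series. Expanding by the binomial theorem, we obtain $\kappa[[t]]$-linear operators on $\kappa[z^{\pm1}][[t]]$. The coefficient of $t^r$ is continuous in $g$, is a polynomial in $\nu$ of degree at most $r$, and shifts exponents by at most $r$.

For $\nu=n$ the span of $z^{-n},\dots,z^n$ is stable. The map $z^m\mapsto v_1^{n+m}v_2^{n-m}$ identifies it with a lattice in $V_n\otimes\kappa((t))$, on which $F^i$ is spanned by the $z^m$ with $m\geq i$.

\textbf{Step 2: the equations.} Let $U$ be the space of continuous maps $f$ from $G_\Sigma$ to a finite-dimensional subspace of $\kappa[z^{\pm1}]$ such that
\begin{equation}\label{gauge}
f(G_p)\subset\kappa[z],\qquad f(\tau)\in\kappa,\qquad f_0(j)=0.
\end{equation}
Here $f_0$ is the coefficient of $z^0$. Let $\sigma\in G_p$ correspond to $p\in\Q_p^\times$. For $f\in U[[t]]$ put
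\[D(\nu)f=\Big((g,h)\mapsto g*_\nu f(h)-f(gh)+f(g),\ \ t\,f_0(\sigma)\Big).\]
This operator has the form required in Lemma \ref{linear}, with $U'$ the direct sum of $\kappa$ and the space of maps $G_\Sigma^2\to\kappa[z^{\pm1}]$.

Both $U$ and $D_0$ decompose according to $|m|$. For $m\geq1$, the span of $z^m$ and $z^{-m}$ modulo $t$ is $\Ind_K^\Q\phi^m$. By Shapiro's lemma, an element of $\ker D_0$ with values in this span defines a class in $\Sel_\Sigma(\phi^m)$. The class determines the cocycle, because $f(\tau)=0$ and $\phi(\tau)^m\neq1$. So $\ker D_0$ has no component with $|m|\geq2$. Its other components are spaces of cocycles with values in finite-dimensional representations of $G_\Sigma$. Hence $\ker D_0$ is finite-dimensional.

\textbf{Step 3: if $\Lc(V_n)=0$, then $D(n)$ is not injective.} Represent the generator of $\Sc^0(V_n)\otimes\kappa((t))$ by a cocycle $f$ with $f(G_p)\subset F^0$. Then $f_0(\sigma)=0$. Since $j$ acts on $z^0$ by $-1$, we can subtract the coboundary of a multiple of $z^0$ to get $f_0(j)=0$. Since $\tau-1$ is invertible on $F^1$, we can then subtract the coboundary of an element of $F^1$ to make $f(\tau)$ a multiple of $z^0$. This does not change $f_0(j)$. After multiplication by a power of $t$, the cocycle is a non-zero element of $\ker D(n)$.

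\textbf{Step 4: $D(1)$ is injective.} Let $f\in\ker D(1)$, and let $f^\sharp$ be its part with $|m|\geq2$. The span of $z^{-1},1,z$ is stable under $*_1$. So the lowest non-zero coefficient of $f^\sharp$ in $t$, if there were one, would lie in $\ker D_0$. By Step 2, $f^\sharp=0$. By \eqref{complete}, $f$ then defines a class in the line $\Sc^0(V_1)\otimes\kappa((t))$.

As in \cite{Hi04}, this line contains the class of the trace-free part of $\frac{d\rho}{dt}\rho^{-1}$. The image of that class in $H^1(G_p,\gr^0)$ is a non-zero multiple of $\delta^{-1}\frac{d\delta}{dt}$. This does not vanish at $\sigma$, because $\delta(p)\notin\kappa$. But $f_0(\sigma)=0$, so the class of $f$ is zero.

Write $f(g)=(g-1)v$. The operator $\tau-1$ is invertible on $V_1/F^0$, so \eqref{gauge} gives $v\in F^0$. Next, $f_0(j)=0$ gives $v\in F^1$. Finally, $(\tau-1)v$ lies in $F^1$ and is a multiple of $z^0$, so $v=0$.

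The theorem follows from Steps 3 and 4 and Lemma \ref{linear}.
\end{proof}

\subsection{Existence of families with a CM point}

We construct examples by raising the level of a CM family. The link between anticyclotomic Selmer groups and congruences with non-CM families is that of \cite{HT94}.

\begin{proposition}\label{exist}
Let $\bar\xi\colon G_K\to\overline\F_p^\times$ have conductor prime to its conjugate and to $\bar\pf$. Assume that $\bar\xi/\bar\xi^j$ has order greater than $2$ on $G_{K_\pf}$. Then infinitely many non-CM Hida families with residual representation $\Ind_K^\Q\bar\xi$ satisfy the hypotheses of Theorem \ref{cm}.
\end{proposition}

For instance, let $p\geq7$ and let $K$ have class number one and units $\pm1$. One can take $\bar\xi$ of conductor $\pf$ and order $(p-1)/2$. Then $\bar\delta\neq\omega$, so these families have no member which is Steinberg at $p$.

\begin{proof}
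Let $\xi_0$ be the Teichm\"uller lift of $\bar\xi$, and let $\Sigma_0$ consist of $p$ and the primes where $\Ind\,\xi_0$ ramifies. Let $\lambda\colon G_K\to1+p\Z_p$ be non-trivial and unramified outside $\pf$. Put $\phi_0=\xi_0/\xi_0^j$ and $\vartheta=\lambda/\lambda^j$.

\textbf{Step 1: vanishing near characters of finite order.} By Brumer's theorem \cite{Br}, the only $\Z_p$-extension unramified outside $\pf$ of a finite abelian extension of $K$ is the one coming from $K$. So $\Sel_{\Sigma_0}$ vanishes for every non-trivial character of finite order.

Apply the proof of Lemma \ref{control} to $\phi_0^m$ over the $\Z_p$-extension cut out by $\vartheta$. It shows that the dual Selmer module is torsion, and then that $\Sel_{\Sigma_0}(\phi_0^m\vartheta^s)=0$ for all but finitely many $s\in\Z_p$. As $\phi_0$ has finite order, there is $M$ such that
\begin{equation}\label{small}
\Sel_{\Sigma_0}(\phi_0^m\vartheta^s)=0\quad\text{for all }m\in\Z\text{ and all }0\neq s\in p^M\Z_p.
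\end{equation}

\textbf{Step 2: choice of an auxiliary prime.} Since $\vartheta$ is anticyclotomic of infinite order, some $g\in G_K$ has $\phi_0(g)=\chi(g)=1$ and $\vartheta(g)\neq1$. By Chebotarev's theorem there are split primes $\ell=\lf\bar\lf\notin\Sigma_0$ such that the values of these three characters at $\Fr_\lf$ are arbitrarily close to their values at $g$. Then
\[s=\log_p\ell/\log_p\vartheta(\Fr_\lf)\]
is non-zero and arbitrarily small. Take $s\in p^M\Z_p$, and put $\xi=\xi_0\lambda^s$, $\phi=\phi_0\vartheta^s$ and $\Sigma=\Sigma_0\cup\{\ell\}$.

The character $\phi$ equals $\chi$ at $\lf$ and $\chi^{-1}$ at $\bar\lf$. For $m\geq2$ we have $H^1(\Q_\ell,\chi^{\pm m})=0$, so \eqref{small} gives $\Sel_\Sigma(\phi^m)=0$.

For $m=1$ we use the Greenberg--Wiles formula over $K$. The places $\pf$, $\bar\pf$, $\infty$ and $\lf$ contribute at least $1$, $0$, $-1$ and $1$. The other places contribute non-negative terms, and the global $H^0$ terms vanish. Hence $\Sel_\Sigma(\phi)\neq0$.

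\textbf{Step 3: a non-CM component.} Let $\mathcal R$ be the universal ring for deformations of $\Ind\,\bar\xi$ which are unramified outside $\Sigma$ and have an unramified quotient at $p$ lifting $\bar\xi^j$. Our assumptions imply that $\Ind\,\bar\xi$ is modular, $p$-distinguished, absolutely irreducible over the quadratic subfield of $\Q(\zeta_p)$, and of Wiles's type (B) at its ramified primes other than $p$. By \cite[Theorem 3.3]{Wi95} and \cite{TW}, $\mathcal R$ is a reduced local component of a Hida--Hecke algebra. Its irreducible components are Hida families. Let $x$ be the point given by $\Ind\,\xi$.

The off-diagonal part of $\mathrm{ad}(\Ind\,\xi)$ is $\Ind\,\phi$. A non-zero class in $\Sel_\Sigma(\phi)$ is represented by an off-diagonal cocycle which is strictly upper triangular on $G_p$. After scaling, it defines a non-trivial ordinary first order deformation of $\Ind\,\xi$, whose trace is constant on $G_K$. Since $\Ind\,\xi$ is absolutely irreducible, the trace cannot be constant on all of $G_\Sigma$. So the universal trace of some $g'\notin G_K$ is non-zero in $\mathcal R_x$. As $\mathcal R$ is reduced, it is non-zero on some component through $x$.

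That component has no CM by $K$. It has no CM by another field either, since $\phi$ has infinite order. A prime above $x$ in its normalization satisfies the hypotheses of Theorem \ref{cm}. Finally, a non-CM family has only finitely many points induced from $K$, while Step 2 provides infinitely many values of $s$.
\end{proof}

\end{document}
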